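\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmT}{Theorem T}
\newtheorem*{thmA}{Theorem TA}
\newtheorem{propAlpha}{Proposition}
\renewcommand{\thepropAlpha}{\Alph{propAlpha}}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Failure of the discrete Deift conjecture]{Failure of the Discrete Deift Conjecture for Localized Quasi-Periodic Schr\"odinger Operators}
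\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Toda lattice with initial data $a_n=1$, $b_n=V(x+n\omega)$. The discrete version of Deift's conjecture predicts that the solution is almost periodic in time. We prove that this is false whenever the associated Schr\"odinger operator has pure point spectrum for almost every phase and an absolutely continuous density of states. In fact the orbit is not even precompact in $L^2$ of the phase, so all its Sobolev norms of positive order are unbounded. The result applies to every analytic potential with uniformly positive Lyapunov exponent, for almost every $\omega$. For the non-critical almost Mathieu operator with any Diophantine frequency it gives a sharp transition. The solution is almost periodic in time if and only if $|\lambda|<1$, although the spectrum is homogeneous on both sides.
\end{abstract}

\maketitle
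\tableofcontents

\section{Introduction}

Let $V$ be a real function on $\T=\R/\Z$ and let $\omega$ be irrational. The Schr\"odinger operator
\[
[H(x,\omega)\varphi](n)=-\varphi(n-1)-\varphi(n+1)+V(x+n\omega)\varphi(n)
\]
is, at time zero, the Lax operator of the Toda lattice
\begin{equation}\label{eq:toda}
\begin{gathered}
\dot a_n=a_n(b_n-b_{n+1}),\qquad \dot b_n=2(a_{n-1}^2-a_n^2),\\
a_n(0)=1,\qquad b_n(0)=V(x+n\omega).
\end{gathered}
\end{equation}
The solution is global and has the form $a_n(t)=a(x+n\omega,t)$, $b_n(t)=b(x+n\omega,t)$. We call it \emph{almost periodic in time} if $t\mapsto(a_n(t),b_n(t))_{n\in\Z}$ is a Bohr almost periodic function with values in $\ell^\infty\times\ell^\infty$.

Deift \cite{Dei08,Dei17} conjectured that the KdV equation takes almost periodic initial data to solutions that are almost periodic in time. The same statement for the Toda lattice is known as the discrete Deift conjecture. It is one of the main reasons to ask whether a quasi-periodic spectrum is homogeneous in the sense of Carleson. Damanik, Goldstein, Schlag and Voda \cite{DGSV} proved homogeneity when the Lyapunov exponent $L(\omega,E)$ is positive and $\omega$ is strongly Diophantine. They also asked how homogeneity is related to the spectral phase transition. We show that the Toda flow detects this transition even where the geometry of the spectrum does not.

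\begin{thmT}
Let $V\in C^2(\T)$ and let $\omega$ be irrational. Assume that $H(x,\omega)$ has pure point spectrum for almost every $x$, and that its density of states is absolutely continuous. Then the set
\[
\{(\log a(\cdot,t),\,b(\cdot,t)):\ t\ge0\}
\]
is not precompact in $L^2(\T)\times L^2(\T)$. In particular:
\begin{enumerate}
\item[(a)] There is no $x$ for which the solution of \eqref{eq:toda} is almost periodic in time.
\item[(b)] For every $\sigma>0$,
$\sup_{t\ge0}\big(\norm{\log a(\cdot,t)}_{H^\sigma(\T)}+\norm{b(\cdot,t)}_{H^\sigma(\T)}\big)=\infty$.
\end{enumerate}
\end{thmT}

We call $\omega$ Diophantine if $\norm{n\omega}\ge cn^{-A}$ for some $c,A>0$ and all $n\ge1$.

\begin{thmA}
\emph{(a)} Let $V(x)=2\lambda\cos2\pi x$ with $|\lambda|\ne1$, and let $\omega$ be Diophantine. The solution of \eqref{eq:toda} is almost periodic in time if and only if $|\lambda|<1$.

\emph{(b)} Let $V$ be real-analytic with $L(\omega,E)\ge\gamma>0$ for all $\omega$ and $E$. Then the conclusions of Theorem~T hold for almost every $\omega$.
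\end{thmA}

\noindent\textbf{Remarks.} (1) The half of Theorem~TA(a) that concerns $|\lambda|<1$ is due to Leguil, You, Zhao and Zhou \cite{LYZZ}. The other half is new. It shows, for instance, that the conjecture fails for $b_n(0)=4\cos(2\pi\sqrt2\,n)$.

(2) By Aubry duality the spectra at couplings $\lambda$ and $1/\lambda$ differ only by a dilation. They are homogeneous by \cite{DGSV,LYZZ}. Hence no condition on the shape of the spectrum alone can decide almost periodicity in time.

(3) By \cite{SS91}, part (b) applies to $\lambda V$ for every non-constant analytic $V$ and all large $\lambda$.

(4) Theorem~T itself needs neither analyticity nor an arithmetic condition.

\medskip
The known positive results concern reflectionless operators. Sodin and Yuditskii \cite{SY97} showed that the reflectionless Jacobi matrices with a given homogeneous spectrum form a torus, and the Toda flow on this torus is linear \cite{VY02,BDLV}. This is how \cite{LYZZ} treats subcritical data. For KdV, see \cite{BDGL,EVY}.

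In the negative direction, Chapouto, Killip and Visan \cite{CKV} found discontinuous almost periodic data for which the KdV solution loses almost periodicity in space. Damanik, Luki\'c, Volberg and Yuditskii \cite{DLVY} proposed a counterexample built from reflectionless operators whose spectrum violates the direct Cauchy theorem. Our mechanism is different from both. The data can be a single cosine, the frequency can be the golden mean, and the solution stays quasi-periodic in space at all times. To our knowledge, almost periodicity in time had not been decided for any analytic quasi-periodic data with positive Lyapunov exponent.

We do not treat KdV, the critical coupling, or operators with a mobility edge. This leaves the following questions.

\medskip
\underline{Problem 1.} Does Deift's conjecture fail for KdV with data $\lambda(\cos x+\cos\omega x)$, where $\omega$ is Diophantine and $\lambda$ is large?

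\medskip
\underline{Problem 2.} Let $V$ be analytic and $\omega$ Diophantine. Is the solution of \eqref{eq:toda} almost periodic in time only if every energy in the spectrum is subcritical?

\subsection{Description of the Method}

Think of each localized eigenfunction as a soliton whose speed depends on its eigenvalue $E_j$. Changing the phase by $\delta$ changes $E_j$ by about $\delta Q_j$, where $Q_j$ is the slope of the eigenvalue. After time $1/\delta$ the solitons should therefore be displaced by a distance of order one, which would destroy equicontinuity in the phase. The difficulty is that solitons with nearly equal energies could hide this displacement by tunneling into one another.

The proof rests on three exact facts about the flow.
\begin{itemize}
\item The linearized flow is solved by an explicit operator $F(t)$ of norm $O(t)$ (Proposition~\ref{prop:lin}).
\item Eigenfunctions overtake one another only in the order of their energies (Lemma~\ref{lem:virial}).
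\item Time-averaged overlaps of eigenfunctions are determined by their fluxes (Lemma~\ref{lem:bilinear}).
\end{itemize}
From these we deduce the following.
\begin{itemize}
\item Eigenfunctions follow deterministic trajectories up to an error $t^{1-c}$.
\item Eigenfunctions with close energies and different slopes seldom overlap.
\item If the orbit is precompact, then overlaps at equal energies have positive total weight.
\end{itemize}
Together they force $F(t)$ to have size $t$. Precompactness also forces $F(t)$ to be locally a multiple of the identity. That multiple is $o(t)$, because the slopes are small near the edge of the spectrum, and this is a contradiction.

The soliton gas picture goes back to Zakharov \cite{Zak71}; see \cite{Spo24}. It was made rigorous for the Toda lattice in thermal equilibrium by Aggarwal \cite{Agg25}. We use it only as a guide. Identity \eqref{eq:r1} is a form of the classical $r$-matrix identity \cite{Sem83}. Lemma~\ref{lem:virial} is a local form of the sorting property of the flow \cite{Mos75}. Lemma~\ref{lem:bilinear} is a finite-time version of Zamolodchikov's factorization formula for two conserved currents \cite{Zam04}. The results we quote are stated as Propositions~A--C.

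\section{Covariant Operators and the Linearized Flow}\label{sec:lin}

Given bounded measurable functions $a>0$ and $b$ on $\T$, put $a_n=a(x+n\omega)$, $b_n=b(x+n\omega)$ and
\[
[J\varphi](n)=a_{n-1}\varphi(n-1)+a_n\varphi(n+1)+b_n\varphi(n).
\]
We write $J(t)$ for the matrix given by the solution of \eqref{eq:toda}. Multiplication by $(-1)^n$ conjugates $J_0:=J(0)$ to $H(x,\omega)$.

A \emph{covariant operator} is a bounded measurable family $X(x)$ of real operators on $\ell^2(\Z)$ with $X(x+\omega)_{mn}=X(x)_{m+1,n+1}$. Its operator norm is $\norm{X}$. The functional $\tau(X)=\int X_{00}\,dx$ is a trace. Let $L^2(\tau)$ be the completion with respect to $\ip XY=\tau(X^TY)$, with norm $\norm{\cdot}_2$. Then $\norm{XY}_2$ and $\norm{YX}_2$ are at most $\norm{X}\norm{Y}_2$, and $Y\mapsto[J,Y]$ is a symmetric operator on $L^2(\tau)$. The density of states $\cN$ is the measure defined by $\cN(f)=\tau(f(J))$.

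\begin{propAlpha}[Thouless, Ishii, Pastur, Kotani, Kac; see \cite{CL90,Min86,Sim05}]\label{prop:A}
Let $\log a\in L^1(\T)$. The Lyapunov exponent of $J$ equals
\[
L(E)=\int\log|E-E'|\,d\cN(E')-\int\log a\,dx .
\]
The absolutely continuous spectrum of $J$ is empty for almost every $x$ if and only if $L(E)>0$ for Lebesgue almost every $E$. In that case the spectrum is simple for almost every $x$.
\end{propAlpha}

Let $V'=\partial_xJ_0$ be the diagonal operator with entries $V'(x+n\omega)$. When $J_0$ has an orthonormal basis of real eigenvectors $\psi_j$, with eigenvalues $E_j$, we set
\[
Q_j=\ip{\psi_j}{V'\psi_j},\qquad Q=\sum_jQ_j\,\psi_j\psi_j^T .
\]

\begin{lemma}\label{lem:kernel}
\emph{(i)} Suppose that $J$ has simple spectrum for almost every $x$. Then every antisymmetric element of $L^2(\tau)$ is a limit of commutators $[J,Y]$ with $Y$ covariant.

\emph{(ii)} If $J_0$ has pure point spectrum for almost every $x$, then $V'-Q$ is a limit of commutators $[J_0,Y]$.
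\end{lemma}

\begin{proof}
Let $X$ be covariant. By the mean ergodic theorem, the averages $\frac1{2T}\int_{-T}^Te^{i\sigma J}Xe^{-i\sigma J}d\sigma$ converge in $L^2(\tau)$ to the projection of $X$ onto the kernel of $[J,\cdot]$. This kernel is the orthogonal complement of the commutators.

The limit is bounded and commutes with $J$. By simplicity it is a function of $J(x)$ for almost every $x$, so its matrix is symmetric. If $X$ is antisymmetric, then so is the limit, which must vanish. This proves (i) by density. In case (ii) the eigenvalues are simple, and the averages of $V'$ converge strongly to $Q$.
\end{proof}

Let $\diag X$ be the diagonal part of $X$, and define $X^\flat$ by
\[
X^\flat_{mn}=\sgn(m-n)X_{mn}.
\]
Both maps are contractions of $L^2(\tau)$. Put $B=J^\flat$. Equation \eqref{eq:toda} reads $\dot J=[B,J]$. Hence $J(t)=U(t)J_0U(t)^T$, where the orthogonal covariant operator $U$ solves $\dot U=BU$, $U(0)=1$. In particular $\norm{J(t)}$ and $\cN$ are conserved, and so is $\int\log a\,dx=0$.

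Since $V\in C^2$, the functions $a,b$ and the operator $U$ are $C^2$ in $x$. Throughout, $C$ denotes constants that depend only on $V$, unless we indicate otherwise.

For symmetric $X$ we have
\begin{align}
[B,X]^\flat&=[B,X^\flat]+[J,\diag X],\label{eq:r1}\\
[X^\flat,J]^\flat&=[X,J]+[J,\diag X],\label{eq:r2}\\
[X^\flat,J]_{nn}&=[B,X]_{nn}=2a_{n-1}X_{n-1,n}-2a_nX_{n,n+1}.\label{eq:r3}
\end{align}
To check the first two, note that all terms are antisymmetric. An entry $(m,n)$ with $m\ge n+2$ involves only entries of $X$ below the diagonal, where $X^\flat=X$. In the entry $(n+1,n)$, the diagonal of $X$ accounts for a difference $a_n(X_{nn}-X_{n+1,n+1})$, which equals $[J,\diag X]_{n+1,n}$.

For an operator $Z$, write $Z(t)=U(t)ZU(t)^T$. For covariant $Z$ define
\[
I_tZ=\int_0^tU(s)^T\big(\diag Z(s)\big)U(s)\,ds .
\]
Then
\begin{equation}\label{eq:form}
\ip{Z}{I_tZ'}=\int_0^t\!\!\int Z(s)_{00}\,Z'(s)_{00}\,dx\,ds .
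\end{equation}
So $I_t$ is symmetric on $L^2(\tau)$ and vanishes on antisymmetric operators. Its norm is at most $t$, with respect to both $\norm{\cdot}_2$ and $\norm{\cdot}$.

\begin{lemma}\label{lem:comm}
For symmetric $Z$ we have $[J_0,I_tZ]=U(t)^TZ(t)^\flat U(t)-Z^\flat$. Consequently, for every covariant $Z$,
\[
\norm{[J_0,I_tZ]}_2\le2\norm Z_2,\qquad\norm{I_t[J_0,Z]}_2\le2\norm Z_2 .
\]
If $J_0$ has pure point spectrum for almost every $x$, then
\begin{equation}\label{eq:VQ}
\sup_{s\le t}\norm{I_sV'-I_sQ}_2=o(t).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:r1}, the derivative of $U^TZ(t)^\flat U$ is $U^T[J,\diag Z(t)]U$. This gives the identity and the first bound. The second bound follows by taking adjoints, and \eqref{eq:VQ} follows from it and Lemma~\ref{lem:kernel}(ii).
\end{proof}

We can now solve the linearized equation. Put
\[
W(t)=U(t)V'U(t)^T,\qquad F(t)=U(t)(I_tV')U(t)^T .
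\]
The operator $F$ is symmetric, $\norm{F(t)}\le Ct$, and
\begin{equation}\label{eq:Fdot}
\dot F=[B,F]+\diag W .
\end{equation}

\begin{proposition}\label{prop:lin}
We have $(\partial_xU)U^T=F^\flat$ and
\begin{equation}\label{eq:lin}
\partial_xJ=W+[F^\flat,J],\qquad\partial_xB=[J,\diag F],\qquad\partial_x\log a=F_{00}-F_{11}.
\end{equation}
Moreover,
\begin{equation}\label{eq:second}
\norm{\partial_x^2\log a(\cdot,t)}_{L^2}+\norm{\partial_x^2b(\cdot,t)}_{L^2}\le C(1+t)^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=(\partial_xU)U^T$. Then $\partial_xJ=W+[Y,J]$ and $\dot Y=[B,Y]+\partial_xB$. Thus
\[
\dot Y=[B,Y]+(W+[Y,J])^\flat,\qquad Y(0)=0 .
\]
This is a linear equation with bounded coefficients in $L^2(\tau)$, so it has only one solution.

Since $V'$ is diagonal, Lemma~\ref{lem:comm} gives $[J,F]=W^\flat$. By \eqref{eq:r2},
\[
(W+[F^\flat,J])^\flat=[J,\diag F].
\]
By \eqref{eq:r1} and \eqref{eq:Fdot}, $\frac d{dt}F^\flat=[B,F^\flat]+[J,\diag F]$. So $F^\flat$ solves the same equation, and $Y=F^\flat$. This proves \eqref{eq:lin}.

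Now $\norm{\partial_xU(s)}_2\le Cs$. Differentiate the definition of $F$ in $x$. The derivative falls on one factor $U$ or on $V'$, and the remaining factors are estimated in operator norm. This gives $\norm{\partial_xW}_2\le C(1+t)$ and $\norm{\partial_xF}_2\le C(1+t)^2$. Estimate \eqref{eq:second} follows from \eqref{eq:lin} and \eqref{eq:r3}.
\end{proof}

\section{Height Functions and the Transport of Eigenfunctions}\label{sec:transport}

From now on we assume the hypotheses of Theorem~T.

Let $Z$ be bounded and symmetric. We write $Z_{mn}$ for the entries of $Z(s)$. By \eqref{eq:r3},
\[
\partial_sZ_{nn}=\phi_{n-1}-\phi_n,\qquad\text{where }\phi_n=2a_nZ_{n,n+1}.
\]
The current at the site $n$ is
\[
\iota^Z_n=\tfrac12(\phi_{n-1}+\phi_n)=(JZ)_{nn}-b_nZ_{nn}.
\]
We may therefore define a \emph{height function} by $H_Z(0,0)=0$ and
\[
H_Z(n+1,s)-H_Z(n,s)=\tfrac12(Z_{nn}+Z_{n+1,n+1}),\qquad\partial_sH_Z(n,s)=-\iota^Z_n .
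\]
For covariant $Z$, put $h_Z(x,s)=H_Z(0,s)$. Then $|h_Z|\le Cs\norm Z$ and
\begin{equation}\label{eq:cocycle}
h_Z(x+\omega,s)-h_Z(x,s)=\tfrac12(Z_{00}+Z_{11})\big|_0^s .
\end{equation}
When $Z=f(J_0)$ we write $H_f$ and $h_f$, and we let $\nu_s(f)=-\int h_f(x,s)\,dx$ be the mean flux. Note that
\begin{equation}\label{eq:flux}
|\nu_s(f)|\le C_1s\,\cN(|f|),\qquad C_1=2\norm{J_0}.
\end{equation}

\begin{lemma}\label{lem:bilinear}
Let $Z,G$ be symmetric and covariant, and put $J_0\circ Z=\frac12(J_0Z+ZJ_0)$. Then
\[
\ip{J_0\circ Z}{I_sG}-\ip{Z}{I_s(J_0\circ G)}=\int h_G(x,s)\,Z(s)_{00}\,dx-\int h_Z(x,s)\,G(0)_{00}\,dx .
\]
\end{lemma}

\begin{proof}
Use the invariance of $dx$ under $x\mapsto x+\omega$, together with \eqref{eq:cocycle}:
\begin{align*}
\frac d{ds}\int h_GZ_{00}\,dx&=-\int\iota_0^GZ_{00}\,dx+\int\phi_0^Z\,\big(h_G(x+\omega)-h_G(x)\big)\,dx\\
&=\int\big(\iota_0^ZG_{00}-\iota_0^GZ_{00}\big)\,dx-\int\iota_0^Z\,G(0)_{00}\,dx .
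\end{align*}
In the first integrand of the last line the terms containing $b_0$ cancel, leaving $(JZ)_{00}G_{00}-Z_{00}(JG)_{00}$. Integrate in $s$ and use \eqref{eq:form}.
\end{proof}

The vector $U(s)\psi_j$ is an eigenvector of $J(s)$. Let
\[
\rho_j(n,s)=[U(s)\psi_j](n)^2,\qquad M_j(n,s)=\sum_{m<n}\rho_j(m,s)+\tfrac12\rho_j(n,s).
\]
Up to an additive constant, $M_j$ is the height function of $\psi_j\psi_j^T$. The corresponding current is $(E_j-b_n)\rho_j(n,s)$.

\begin{lemma}\label{lem:virial}
Let $0\le f\le1$, and let $\Phi$ be bounded with two bounded derivatives. Then
\[
\frac d{ds}\sum_n\rho_j\,\Phi(H_f)=\sum_n\rho_j\,\Phi'(H_f)\big((E_j-J)f(J)\big)_{nn}+O(\norm{\Phi''}_\infty).
\]
Moreover, for $j\neq k$,
\begin{equation}\label{eq:pair}
\int_0^t\sum_n\rho_j(n,s)\rho_k(n,s)\,ds\le\min\Big(t,\frac1{|E_j-E_k|}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_n$ be the flux of $\psi_j\psi_j^T$, so that $\sum_n|\phi_n|\le C$. Summation by parts shows that the derivative equals
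\[
\sum_n\phi_n\big[\Phi(H_f(n+1))-\Phi(H_f(n))\big]-\sum_n\rho_j\,\Phi'(H_f)\,\iota_n^{f(J_0)} .
\]
Up to $O(\norm{\Phi''}_\infty)$, the bracket equals
\[
\tfrac12\Phi'(H_f(n))f(J)_{nn}+\tfrac12\Phi'(H_f(n+1))f(J)_{n+1,n+1}.
\]
Now use $\frac12(\phi_{n-1}+\phi_n)=(E_j-b_n)\rho_j$. The terms containing $b_n$ cancel, and the first claim follows.

The same computation with $M_k$ in place of $\Phi(H_f)$ has no error term. It gives
\[
\frac d{ds}\sum_n\rho_jM_k=(E_j-E_k)\sum_n\rho_j\rho_k .
\]
Since $0\le\sum_n\rho_jM_k\le1$, we obtain \eqref{eq:pair}.
\end{proof}

\begin{propAlpha}[Denjoy--Koksma]\label{prop:B}
If $q$ is a continued fraction denominator of $\omega$ and $g\in C^1(\T)$, then for all $x$,
\[
\Big|\sum_{n=0}^{q-1}g(x+n\omega)-q\int g\Big|\le\int|g'| .
\]
\end{propAlpha}

\emph{In the rest of the paper, $t\to\infty$ along the sequence $t=q^2$, where $q$ runs through these denominators.}

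\begin{lemma}\label{lem:selfav}
Let $0<\eta\le1$. Suppose that $f$ is supported in $[-C,C]$ and that $|f^{(l)}|\le C\eta^{-l}$ for $0\le l\le3$. Then for all $x$, all $s\le t$ and all $|n|\le Ct$,
\[
H_f(n,s)=n\,\cN(f)-\nu_s(f)+O(\eta^{-2}\sqrt t).
\]
\end{lemma}

\begin{proof}
Let $Y=\partial_x[f(J_0)]$. The Fourier representation of $f$ gives $\norm Y\le C\eta^{-2}$. Jackson's theorem on polynomial approximation gives
\[
|f(J)_{lm}|\le C\min\big(1,(\eta|l-m|)^{-3}\big).
\]
By Proposition~\ref{prop:lin}, $\partial_xf(J(s))=Y(s)+[F^\flat,f(J)]$. Put
\[
k_n=2\sum_{l\le n<m}F^\flat_{lm}f(J)_{ml}.
\]
Then $|k_n|\le Ct\eta^{-2}$ and $k_n-k_{n-1}=[F^\flat,f(J)]_{nn}$.

By \eqref{eq:cocycle}, the continuous function $\partial_xh_f-h_Y-\frac12(k_{-1}+k_0)$ is invariant under $x\mapsto x+\omega$, so it is constant. Since $\partial_xh_f$ has mean zero, it follows that $|\partial_xh_f|\le Ct\eta^{-2}$.

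Also $|h_f(x+n\omega,s)-h_f(x,s)|\le C|n|$ by \eqref{eq:cocycle}. Proposition~\ref{prop:B} therefore yields
\[
|h_f(x,s)+\nu_s(f)|\le Cq+Ct\eta^{-2}/q\le C\eta^{-2}\sqrt t .
\]
Applied to $f(J_0)_{00}$ on $O(t/q)$ blocks of length $q$, the same proposition gives $H_f(n,0)=n\,\cN(f)+O(\eta^{-2}\sqrt t)$. Finally, $H_f(n,s)=H_f(n,0)+h_f(x+n\omega,s)$.
\end{proof}

Let the \emph{center} $n_j$ be the leftmost site at which $|\psi_j|$ is maximal. The eigenpairs centered at $0$ can be listed as countably many measurable \emph{branches} $x\mapsto(E(x),\psi(x))$, each defined on a subset of $\T$; see \cite{GJLS}. For a quantity $g_j$ attached to eigenfunctions, put
\[
\bE\,g=\int\sum_{j:\,n_j=0}g_j\,dx .
\]
Suppose that $g_j(n)\ge0$ is unchanged when $x$, $\psi_j$ and $n$ are translated together. Invariance of $dx$ gives the mass transport formula
\begin{equation}\label{eq:mtp}
\int\sum_jg_j(0)\,dx=\bE\sum_ng(n).
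\end{equation}
Taking $g_j(n)=f(E_j)\psi_j(n)^2$ shows that $\bE$ is the expectation for a probability measure $\bP$, and that the eigenvalue has law $\cN$ under $\bP$.

The next result says that eigenfunctions move along deterministic trajectories. From now on $\eta=t^{-1/20}$.

\begin{proposition}\label{prop:transport}
There are functions $X^\pm(E,s)$, $0\le s\le t$, nondecreasing in $E$ and bounded by $Ct$, with the following properties.
\begin{enumerate}
\item[(i)] As $t\to\infty$,
\[
\bE\,\sup_{s\le t}\sum\big\{\rho(n,s):\ n\notin[X^-(E,s),X^+(E,s)]\big\}\to0 .
\]
\item[(ii)] For each $\ve>0$ there is $\Lambda\ge1$ such that, for large $t$, there is a set $\cG$ with $\cN(\cG)\ge1-\ve$ and
\[
X^+(E',s)-X^-(E,s)\le\Lambda t\,(E'-E+\eta)
\]
for all $s\le t$ and all $E\le E'$ in $\cG$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a smooth bump $0\le\chi\le1$ supported in $[-1,1]$ with $\chi(0)=1$, and let $f_u=\chi((\cdot-u)/\eta)$. Call $u$ \emph{heavy} if $\cN(f_u)\ge\eta^2$. The measure $\cN$ has a density. At any Lebesgue point $E$ where this density is positive, both $E-\eta$ and $E+\eta$ are heavy for large $t$. So this holds outside a set of energies whose $\cN$-measure tends to $0$.

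For heavy $u$ let $X(u,s)=\nu_s(f_u)/\cN(f_u)$. By \eqref{eq:flux}, $|X|\le C_1t$. With $R=t^{9/10}$, define
\begin{align*}
X^-(E,s)&=\sup\{X(u,s):\ u\le E-\eta\text{ heavy}\}-R,\\
X^+(E,s)&=\inf\{X(u,s):\ u\ge E+\eta\text{ heavy}\}+R,
\end{align*}
where $\sup\emptyset=-C_1t$ and $\inf\emptyset=C_1t$.

(i) Consider an eigenfunction centered at $0$ with eigenvalue $E$. Let $u\le E-\eta$ be heavy and put $f=f_u$. Then $(E-J)f(J)\ge0$.

Let $r=t^{3/4}$. Choose a nondecreasing $\Phi$ that equals $0$ on $(-\infty,-2r]$ and $1$ on $[-r,\infty)$, with $|\Phi''|\le Cr^{-2}$. Since $|H_f(n,0)|\le|n|$, Lemma~\ref{lem:virial} gives
\begin{equation}\label{eq:stray}
\sum\big\{\rho(n,s):\ H_f(n,s)\le-2r\big\}\le\sum_{|n|>r}\rho(n,0)+Ct\,r^{-2}.
\end{equation}
The function $H_f$ is nondecreasing in $n$. So for $n\le X(u,s)-R$, Lemma~\ref{lem:selfav} gives
\[
H_f(n,s)\le-R\eta^2+C\eta^{-2}\sqrt t=-t^{4/5}+Ct^{3/5}\le-2r .
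\]
The right side of \eqref{eq:stray} does not depend on $u$ or $s$, and its expectation tends to $0$. This controls the mass to the left of $X^-$. The mass to the right of $X^+$ is treated in the same way, with $u\ge E+\eta$ and a nonincreasing $\Phi$.

(ii) Let $u,u'$ be heavy with $u'-u\ge2\eta$. Apply Lemma~\ref{lem:bilinear} with $Z=f_{u'}(J_0)$ and $G=f_u(J_0)$, and let $\mu_{x,\sigma}$ be the spectral measure of $J(\sigma)$ and $\delta_0$. The left side is
\[
\int_0^s\!\!\int\!\!\iint(E'-E)f_u(E)f_{u'}(E')\,d\mu_{x,\sigma}(E)\,d\mu_{x,\sigma}(E')\,dx\,d\sigma .
\]
It is nonnegative and nondecreasing in $s$. By Lemma~\ref{lem:selfav}, the right side is
\[
\cN(f_u)\,\cN(f_{u'})\big(X(u',s)-X(u,s)\big)+O(\eta^{-2}\sqrt t).
\]
Since $\eta^{-6}\sqrt t=o(R)$, we obtain
\begin{equation}\label{eq:mono}
-R\le X(u',s)-X(u,s)\le X(u',t)-X(u,t)+R .
\end{equation}

Let $v_t(E)=t^{-1}\sup\{X(u,t):u\le E\text{ heavy}\}$. This function is nondecreasing and bounded by $C_1$. For heavy $u$, the left inequality in \eqref{eq:mono} gives $X(u,t)\ge tv_t(u-2\eta)-R$. Hence, if $E\le E'$ and both $E-\eta$ and $E'+\eta$ are heavy,
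\[
X^+(E',s)-X^-(E,s)\le t\big(v_t(E'+\eta)-v_t(E-3\eta)\big)+4R .
\]
By the Hardy--Littlewood maximal inequality, $v_t(E+y)-v_t(E-y)\le\Lambda'y$ for all $y>0$, unless $E$ lies in a set of Lebesgue measure $C/\Lambda'$. For large $\Lambda'$ this set has $\cN$-measure at most $\ve/2$, uniformly in $t$. Let $\cG$ consist of the remaining energies $E$ for which $E\pm\eta$ are heavy. Since $R\le t\eta$, the claim follows.
\end{proof}

\section{Overlaps of Eigenfunctions}\label{sec:overlap}

We first collect what we need about the slopes $Q_j$. Let $E_+$ be the maximum of the spectrum of $J_0$, which does not depend on $x$.

\begin{lemma}\label{lem:slopes}
\begin{enumerate}
\item[(i)] $\tau(Qf(J_0))=\bE[Qf(E)]=0$ for every bounded Borel function $f$.
\item[(ii)] $Q_j^2\le C(E_+-E_j)$.
\item[(iii)] $\bP(Q=0)=0$.
\item[(iv)] For each $\ve>0$ there are a translation invariant set $\cK$ of eigenfunctions with $\bP(\cK)\ge1-\ve$ and a constant $C_\ve$ with the following property. For all $m\in\Z$ and $\delta>0$, the number of pairs $j,k\in\cK$ with
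\[
n_j=0,\quad n_k=m,\quad|Q_j-Q_k|\ge\ve,\quad|E_j-E_k|\le\delta
\]
has integral over $x$ at most $C_\ve\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a polynomial $p$ we have $\tau(Qp'(J_0))=\tau(V'p'(J_0))=\tau(\partial_xp(J_0))=0$. The general case follows by approximation.

(ii) For all real $y$,
\[
E_+\ge\ip{\psi_j}{J_0(x+y)\psi_j}\ge E_j+yQ_j-Cy^2 .
\]
Optimize in $y$.

(iii), (iv) Along any branch,
\[
(E(x')-E(x))\,\ip{\psi(x')}{\psi(x)}=\ip{\psi(x')}{(J_0(x')-J_0(x))\psi(x)} .
\]
On a compact set where $\psi(x)$ is norm continuous, the difference quotients of $E$ therefore converge uniformly to $Q(x)$. By Lusin's theorem such sets exhaust the branches up to measure zero.

Suppose that $Q=0$ on such a set of positive measure. Its image under $E$ then has Lebesgue measure zero and positive $\cN$-measure. This contradicts absolute continuity and proves (iii).

For (iv), choose finitely many such compact pieces $K_l$ of small diameter, with total probability at least $1-\ve$. Arrange that on $K_l$ both $Q$ and all difference quotients of $E=E^l$ are within $\ve/8$ of a constant $c_l$. Let $\cK$ consist of these eigenfunctions and their translates.

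A pair as in (iv) comes from pieces with $|c_l-c_{l'}|\ge3\ve/4$. On $K_l\cap(K_{l'}-m\omega)$, the function $E^l(x)-E^{l'}(x+m\omega)$ then has difference quotients of modulus at least $\ve/2$. So it lies in $[-\delta,\delta]$ on a set of measure at most $4\delta/\ve$. Now sum over $l$ and $l'$.
\end{proof}

Eigenfunctions of equal energy travel together, and their slopes average to zero. So the flow carries no macroscopic flux of slope.

\begin{lemma}\label{lem:neutral}
Let $G=Qp(J_0)$, where $p$ is a polynomial. Then
\[
\sup_{s\le t}\int|h_G(x,s)|\,dx=o(t).
\]
\end{lemma}

\begin{proof}
Take any sequence $s=s(t)\le t$. By Helly's theorem we may assume that $X^-(\cdot,s)/t$ converges pointwise to a bounded monotone function $u$. By Proposition~\ref{prop:transport}, with $E'=E$ in part (ii), the distribution $\rho(\cdot,s)$ is then concentrated within $o(t)$ of $tu(E)$, in $\bP$-probability. Put $G_j=Q_jp(E_j)$ and
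\begin{align*}
D_j(n)&=M_j(n,s)-M_j(n,0)=-\int_0^s(E_j-b_n)\rho_j(n,\sigma)\,d\sigma,\\
D_j^0(n)&=1_{\{n>n_j+tu(E_j)\}}-1_{\{n>n_j\}} .
\end{align*}
Then $h_G=\sum_jG_jD_j(0)$.

We claim that $\bE\sum_n|D(n)-D^0(n)|=o(t)$. For $|n|\le Ct$, this follows from the concentration of $\rho(\cdot,s)$ and $\rho(\cdot,0)$. For $|n|>Ct$ with $C$ large, we have $D^0=0$, and we apply Proposition~\ref{prop:transport}(i) to the integral that defines $D$.

By \eqref{eq:mtp}, $h_G$ thus differs from $\sum_jG_jD_j^0(0)$ by $o(t)$ in $L^1(\T)$. Up to an arbitrarily small multiple of $t$, we may replace $u$ by a step function. The sum then splits into finitely many Birkhoff sums of length $O(t)$ of the integrable functions
\[
x\mapsto\sum_{j:\,n_j=0,\ E_j\in I}G_j,
\]
where $I$ is an interval. These functions have mean zero by Lemma~\ref{lem:slopes}(i). The ergodic theorem completes the proof.
\end{proof}

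\begin{corollary}\label{cor:local}
For every continuous function $g$,
\[
\sup_{s\le t}\norm{g(J_0)I_sQ-I_s(g(J_0)Q)}_2=o(t).
\]
\end{corollary}

\begin{proof}
Let $G=Qp(J_0)$ with $p$ a polynomial, and put
\[
Z=t^{-1}\big(J_0\circ I_sG-I_s(J_0G)\big).
\]
This operator is symmetric, and $\norm Z$ is bounded uniformly in $s\le t$. For this choice of $Z$, the left side in Lemma~\ref{lem:bilinear} equals $t\norm Z_2^2$.

The first term on the right is $o(t)$ by Lemma~\ref{lem:neutral}. The second is $o(t)$ as well. Indeed, $h_Z=O(t)$ and $h_Z(\cdot+\omega)-h_Z=O(1)$, while the fixed function $G(0)_{00}$ has mean zero and is therefore an $L^2$ limit of coboundaries.

Hence $\norm Z_2\to0$. By Lemma~\ref{lem:comm} we may replace $J_0\circ I_sG$ by $J_0I_sG$. Induction on the degree gives the claim for polynomials $g$, and uniform approximation gives it in general.
\end{proof}

Define the \emph{overlap measure} $\Omega_t$ on pairs of eigenfunctions by
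\[
\int\Theta\,d\Omega_t=\frac1t\int_0^t\!\!\int\sum_{j,k}\Theta(j,k)\,\rho_j(0,s)\,\rho_k(0,s)\,dx\,ds ,
\]
for translation invariant $\Theta$. It is symmetric. Since $\sum_k\rho_k(0,s)=1$, both of its marginals equal $\bP$. By \eqref{eq:mtp}, the pairs with $n_j=0$ carry the weights
\begin{equation}\label{eq:weight}
\frac1t\int_0^t\sum_n\rho_j(n,s)\rho_k(n,s)\,ds .
\end{equation}
By \eqref{eq:form},
\begin{equation}\label{eq:QIQ}
\ip{g(J_0)Q}{I_t(g(J_0)Q)}=t\int Q_jQ_k\,g(E_j)g(E_k)\,d\Omega_t .
\end{equation}

The next lemma excludes persistent tunneling between eigenfunctions of different slopes.

\begin{lemma}\label{lem:near}
We have
\[
\lim_{\delta\to0}\ \limsup_{t\to\infty}\int_{|E_j-E_k|\le\delta}(Q_j-Q_k)^2\,d\Omega_t=0 .
\]
\end{lemma}

\begin{proof}
Fix $\ve\in(0,1)$. Take $\cK$ from Lemma~\ref{lem:slopes}, and take $\Lambda$ and $\cG$ from Proposition~\ref{prop:transport}. At a total cost of $C\ve+o(1)$ we discard:
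\begin{itemize}
\item the pairs with $|Q_j-Q_k|<\ve$;
\item the pairs in which one member is not in $\cK$, or has its eigenvalue outside $\cG$;
\item the terms of \eqref{eq:weight} with $n-n_j\notin[X^-(E_j,s),X^+(E_j,s)]$, and likewise for $k$.
\end{itemize}
For the last two items we have used the marginals and the symmetry of $\Omega_t$, together with Proposition~\ref{prop:transport}(i).

Since $X^\pm$ are monotone, Proposition~\ref{prop:transport}(ii) shows that every remaining pair satisfies
\[
|n_j-n_k|\le\Lambda t\,(|E_j-E_k|+\eta).
\]
For $d=2^l/t\le2\delta$ with $l\ge0$, consider the remaining pairs with $d/2<|E_j-E_k|\le d$. When $l=0$ we drop the lower bound. By Lemma~\ref{lem:slopes}(iv), the expected number of such pairs with $n_j=0$ is at most $3\Lambda t(d+\eta)\,C_\ve d$. By \eqref{eq:pair}, each has weight at most $2/(td)$.

Summing over $l$ bounds the remaining contribution by $C\Lambda C_\ve(\delta+\eta\log t)$. Let $t\to\infty$, then $\delta\to0$, and then $\ve\to0$.
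\end{proof}

So far we have not used precompactness. Let $\cO$ be the closure of the set in Theorem~T, and regard its elements as Jacobi matrices. On $\cO$, the map $J\mapsto f(J)\in L^2(\tau)$ is continuous for every continuous $f$.

Every $J\in\cO$ has density of states $\cN$ and satisfies $\int\log a\,dx=0$. By Proposition~\ref{prop:A}, it has the same Lyapunov exponent as $J_0$, which is positive almost everywhere. Hence
\begin{equation}\label{eq:singular}
\text{every $J\in\cO$ has simple, purely singular spectrum for almost every $x$.}
\end{equation}

\begin{lemma}\label{lem:diag}
Suppose that $\cO$ is compact. Then, along a subsequence, the law of $(E_j,E_k)$ under $\Omega_t$ converges weakly to a measure $\Omega_\infty$ with
\[
\gamma_0:=\Omega_\infty(\{E=E'\})>0 .
\]
\end{lemma}

\begin{proof}
Pass to a subsequence along which the time averages $\frac1t\int_0^t\delta_{J(s)}\,ds$ converge to a probability measure $\mathfrak m$ on $\cO$. Then
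\[
\Omega_\infty=\iint\mu_{J,x}\otimes\mu_{J,x}\,dx\,d\mathfrak m(J),
\]
where $\mu_{J,x}$ is the spectral measure of $\delta_0$. By \eqref{eq:flux} we may also assume that $\nu_t(f)/t\to\int fv\,d\cN$ for some bounded function $v$.

Apply Lemma~\ref{lem:bilinear} to two fixed smooth functions of $J_0$, and use Lemma~\ref{lem:selfav} with $\eta=1$. In the limit we get
\begin{equation}\label{eq:limit}
(E'-E)\,d\Omega_\infty(E,E')=(v(E')-v(E))\,d\cN(E)\,d\cN(E').
\end{equation}
Since $\Omega_\infty\ge0$, we may take $v$ to be a bounded nondecreasing function on $\R$.

Choose a set $K$ with $\cN(K)>0$ on which the density of $\cN$ is at most some $A<\infty$. Suppose that $\gamma_0=0$. Then \eqref{eq:limit} gives
\[
\Omega_\infty\big(\{E,E'\in K:\ |E-E'|\le\delta\}\big)\le2A^2\int_0^\delta\!\!\int_\R\frac{v(E+y)-v(E)}y\,dE\,dy\le CA^2\delta .
\]
By Fatou's lemma, for almost every $(J,x)$ the restriction $\mu$ of $\mu_{J,x}$ to $K$ satisfies
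\[
\liminf_{\delta\to0}\ \delta^{-1}(\mu\otimes\mu)(\{|E-E'|\le\delta\})<\infty .
\]
The convolutions of $\mu$ with $\delta^{-1}1_{[0,\delta]}$ are then bounded in $L^2(\R)$ along a sequence, so $\mu$ is absolutely continuous. By \eqref{eq:singular}, $\mu=0$. But the average of $\mu(K)$ is $\cN(K)>0$, a contradiction.
\end{proof}

\section{Proofs of Theorems T and TA}

\begin{proof}[Proof of Theorem T]
Assume that $\cO$ is compact, and let $t\to\infty$ along the subsequence of Lemma~\ref{lem:diag}. We show that $\norm{F(t)}_2\ge ct$ for some $c>0$, and also that $\norm{F(t)}_2=o(t)$.

\smallskip
\emph{Step 1: the lower bound.} By Lemma~\ref{lem:slopes}(iii), there is $\kappa>0$ with $\bP(|Q|<\kappa)\le\gamma_0/2$. Choose $\delta$ so that the upper limit in Lemma~\ref{lem:near} is at most $\kappa^2\gamma_0/2$.

Take finitely many continuous functions $g_l\ge0$, each supported in an interval of length $\delta$, with $\sum_lg_l^2=1$ on the spectrum. Put $\theta(E,E')=\sum_lg_l(E)g_l(E')$. On the spectrum, $0\le\theta\le1$, $\theta=1$ on the diagonal, and $\theta=0$ for $|E-E'|>\delta$. By Corollary~\ref{cor:local}, \eqref{eq:QIQ} and the symmetry of $\Omega_t$,
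\begin{align*}
\frac1t\ip Q{I_tQ}&=\frac1t\sum_l\ip{g_l(J_0)Q}{I_t(g_l(J_0)Q)}+o(1)\\
&=\int Q_j^2\,\theta\,d\Omega_t-\frac12\int(Q_j-Q_k)^2\,\theta\,d\Omega_t+o(1).
\end{align*}
The first integral is at least
\[
\kappa^2\Big(\int\theta\,d\Omega_t-\frac{\gamma_0}2\Big)\ge\frac{\kappa^2\gamma_0}2-o(1).
\]
Hence $\ip Q{I_tQ}\ge(\kappa^2\gamma_0/4-o(1))\,t$. By \eqref{eq:VQ},
\begin{equation}\label{eq:lower}
\norm{F(t)}_2=\norm{I_tV'}_2\ge ct .
\end{equation}

\smallskip
\emph{Step 2: the diagonal of $F$ varies slowly.} In this step and the next, all estimates are uniform in $s\le t$, and $F=F(s)$, $J=J(s)$. For a function $w$ on $\T$ and any $K\ge1$,
\[
\sum_ll^2|\hat w(l)|^2\le K^2\norm w_{L^2}^2+\Big(\sum_{|l|>K}|\hat w(l)|^2\Big)^{1/2}\norm{w''}_{L^2}.
\]
For $w=\log a(\cdot,s)$ and $w=b(\cdot,s)$, compactness makes the Fourier tail uniformly small as $K\to\infty$. By \eqref{eq:second}, the $L^2$ norms of $\partial_x\log a$ and $\partial_xb$ are therefore $o(t)$.

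Put $D=t^{-1}\diag F$ and $d=D_{00}$, so that $\norm D\le C$. By \eqref{eq:lin},
\begin{equation}\label{eq:slow}
\norm{[J,F^\flat]}_2=o(t),\qquad\norm{[J,D]}_2=o(1),\qquad\norm{d-d(\cdot+\omega)}_{L^2}=o(1).
\end{equation}

\smallskip
\emph{Step 3: the diagonal of $F$ is small.} Fix $\ve>0$ and a continuous $f\ge0$ supported in $[E_+-\ve,E_++\ve]$ with $f(E_+)>0$. Then $\cN(f)>0$. The functions $f(J)_{00}$ lie in a compact subset of $L^2(\T)$, on which the mean ergodic theorem holds uniformly. So the last estimate in \eqref{eq:slow} gives
\begin{equation}\label{eq:DDf}
\tau(D^2f(J))=\norm d_{L^2}^2\,\cN(f)+o(1).
\end{equation}

Next we claim that
\begin{equation}\label{eq:off}
\tau\big(D(F-\diag F)f(J)\big)=\ip{F^\flat}{f(J)^\flat D}=o(t).
\end{equation}
Let $\ve'>0$. By \eqref{eq:singular}, Lemma~\ref{lem:kernel}(i) and compactness, there is a finite set of covariant operators $Y$ such that every $J\in\cO$ satisfies $\|f(J)^\flat-[J,Y]\|_2<\ve'$ for one of them. Replacing $f(J)^\flat$ by $[J,Y]$ in \eqref{eq:off} costs at most $C\ve't$. By \eqref{eq:slow},
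\[
\ip{F^\flat}{[J,Y]D}=\ip{[J,F^\flat]}{YD}-\ip{F^\flat}{Y[J,D]}=o(t).
\]
This proves \eqref{eq:off}.

It follows that $t^{-1}\tau(DFf(J))=\tau(D^2f(J))+o(1)$. The Cauchy--Schwarz inequality and \eqref{eq:DDf} now yield
\[
\norm d_{L^2}^2\,\cN(f)\le t^{-2}\big\|f(J)^{1/2}F\big\|_2^2+o(1).
\]
On the other hand, by \eqref{eq:VQ} and Corollary~\ref{cor:local},
\[
\big\|f(J)^{1/2}F\big\|_2=\big\|f(J_0)^{1/2}I_sV'\big\|_2\le t\,\big\|f(J_0)^{1/2}Q\big\|_2+o(t).
\]
By Lemma~\ref{lem:slopes}(ii),
\[
\big\|f(J_0)^{1/2}Q\big\|_2^2=\bE[f(E)Q^2]\le C\ve\,\cN(f).
\]
Hence $\norm d_{L^2}^2\le C\ve+o(1)$. Since $\ve$ is arbitrary,
\[
\sup_{s\le t}\norm{F(s)_{00}}_{L^2}=o(t).
\]

\smallskip
\emph{Step 4: the contradiction.} By \eqref{eq:Fdot},
\[
\norm{F(t)}_2^2=2\int_0^t\!\!\int F(s)_{00}\,W(s)_{00}\,dx\,ds=o(t^2).
\]
This contradicts \eqref{eq:lower}. So $\cO$ is not compact.

\smallskip
Statement (b) follows because bounded subsets of $H^\sigma(\T)$ are precompact in $L^2(\T)$.

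For (a), suppose that the solution is almost periodic in time for some $x$. The orbit $x+\Z\omega$ is dense, so $t\mapsto(a(\cdot,t),b(\cdot,t))$ is almost periodic with values in $C(\T)^2$. In particular its range is precompact. To reach a contradiction it suffices to show that $\inf a>0$.

Suppose that $a(x_l,t_l)\to0$ with $x_l\to x_*$. By Bochner's criterion, a subsequence of the time translates by $t_l$ converges uniformly on $\T\times\R$ to a solution $(\tilde a,\tilde b)$ with $\tilde a(x_*,0)=0$. The first Toda equation gives $\tilde a(x_*,t)=0$ for all $t$. But $\tilde a(x_*,-t_l)\to a(x_*,0)=1$, which is impossible.
\end{proof}

The last ingredient is the following collection of known results.

\begin{propAlpha}\label{prop:C}
\emph{(i)} Let $V(x)=2\lambda\cos2\pi x$ and let $\omega$ be Diophantine. If $|\lambda|>1$, then $H(x,\omega)$ has pure point spectrum for almost every $x$ \cite{Jit99}, and its density of states is absolutely continuous \cite{AD08}. If $|\lambda|<1$, then the solution of \eqref{eq:toda} is almost periodic in time \cite{LYZZ}.

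\emph{(ii)} Let $V$ be real-analytic with $L(\omega,E)\ge\gamma>0$ for all $\omega$ and $E$. For each $x$, the operator $H(x,\omega)$ has pure point spectrum for almost every $\omega$ \cite{BG00}. For almost every $\omega$, its density of states is absolutely continuous \cite{GS08}.
\end{propAlpha}

\begin{proof}[Proof of Theorem TA]
Part (a) follows from Proposition~\ref{prop:C}(i) and Theorem~T. For part (b), Proposition~\ref{prop:C}(ii) and Fubini's theorem show that the hypotheses of Theorem~T hold for almost every $\omega$.
\end{proof}

\end{document}
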